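\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,a4wide}
\def\Zm{{\mathbb Z}}
\def\Rm{{\mathbb R}}
\def\Tm{{\mathbb T}}
\def\lto{\longrightarrow}
\def\lmto{\longmapsto}
\def\leq{\leqslant}
\def\geq{\geqslant}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\vs}{\vspace{.2cm}}
\newcommand{\st}[1]{\par\vs\noindent\textsc{#1 : }}
\newcommand{\fin}{\hfill$\square$}
\makeatletter
\renewcommand{\section}{\@startsection{section}{1}{0mm}
{-1.2\baselineskip}{\baselineskip}{\centering\scshape}}
\renewcommand{\subsection}{\@startsection{subsection}{2}{0mm}
{-\baselineskip}{0mm}{\normalfont\normalsize\bfseries}}
\makeatother

\begin{document}

\begin{center}
{\Large\scshape Regions of instability without transversality}
\vspace{.7cm}\\
Claude. Autonomous unpublished manuscript
\end{center}

\begin{itshape}
R\'esum\'e :
On d\'emontre un th\'eor\`eme d'instabilit\'e le long d'un cylindre de
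tores \`a moustaches de dimension au moins trois, sans hypoth\`ese de
g\'en\'ericit\'e ni de transversalit\'e. Il s'applique \`a l'exemple
d'Arnold \`a plusieurs rotateurs, autonome ou non, pour tout
$\epsilon>0$ et tout couplage $\mu$ inf\'erieur \`a une constante
ind\'ependante de $\epsilon$.
\vspace{.5cm}

Abstract:
We prove an instability theorem along a cylinder of whiskered tori of
dimension at least three, with no assumption of genericity or
transversality. Under a condition on the normal linearization, doubled
separatrices are the only possible obstruction. The theorem applies to
Arnold's example with several rotators, autonomous or not, for every
$\epsilon>0$ and every coupling $\mu$ below a constant independent of
$\epsilon$. In these systems one orbit accumulates on the whole cylinder.
\end{itshape}

\vspace{1cm}

The theory of Birkhoff and Mather applies to every twist map: orbits travel
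across the annulus unless an invariant circle stops them. Mather \cite{M}
and Bernard \cite{B1} extended its variational mechanism to several degrees
of freedom. Bernard pointed out that relevant examples were missing in
higher dimension, and that the resulting theorem says nothing about
autonomous systems. Instability has since been established for large
classes of \emph{generic} systems. It remains very hard to decide whether a
\emph{given} analytic nearly integrable system is unstable.

The difficulty is already present in the example of Arnold \cite{A}. A
parameter $\epsilon$ creates a cylinder of whiskered tori, and a second
parameter $\mu$ splits their separatrices. The splitting is exponentially
small in $\epsilon$, and Arnold took $\mu$ exponentially small in order to
compute it. When $\mu$ is fixed, the splitting is expected to be governed by
harmonics whose order tends to infinity, and there is no reason for the
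whiskers to be transverse at all frequencies.

We show here that transversality is not needed as soon as the tori have
dimension at least three. A barrier to diffusion then has to cross
resonances, and at these crossings it imposes an identity on the Lyapunov
exponent of the cylinder. This exponent is given by a linear equation, and
the identity can be disproved by hand.

\subsection{}\label{example}
Let $\Tm=\Rm/2\pi\Zm$. On $T^*(\Tm\times\Tm^n)$, with coordinates
$(q,\theta,p,I)$, we consider
\begin{equation}\label{arnold}
H_\epsilon=H_0(I)+\frac{p^2}{2}
+\epsilon(\cos q-1)\big(1-\mu f(\theta)\big),
\qquad
f(\theta)=\sum_{k\in F}f_k\cos (k\cdot\theta),
\end{equation}
where $F$ is a finite subset of $\Zm^n\setminus\{0\}$ and $f_k>0$. The
function $H_0$ is either
$$
\tfrac12|I|^2
\qquad\text{or}\qquad
I_1+\tfrac12(I_2^2+\dots+I_n^2).
$$
In the second case $\theta_1$ is the time, and the system is time-periodic
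with $n-1$ rotators. Arnold's own example corresponds to $n=2$ and, after a
shift of the angles, to $f=\cos\theta_1+\cos\theta_2$. The energy shell
$\{H_\epsilon=e\}$ contains the invariant cylinder
$\Lambda=\{q=p=0,\ H_0(I)=e\}$.

\st{Theorem}
\emph{Assume that $n\geq3$ and that $F$ spans $\Rm^n$. There is a number
$\mu_0>0$, depending only on $f$, with the following property. For all
$\mu\in\,]0,\mu_0[$, all $\epsilon>0$ and all $e>0$, the shell
$\{H_\epsilon=e\}$ contains an orbit whose $\omega$-limit set contains
$\Lambda$. More precisely, any sequence of open sets meeting $\Lambda$ is
visited in the prescribed order by some orbit of the shell.}
\vs

No value of the parameters is excluded, and no resonance is avoided. The
condition on $F$ is necessary, since $v\cdot I$ is a first integral when $v$
is orthogonal to $F$. If $F$ is a basis, the signs and phases of the
harmonics play no role, because they can be changed by a shift of $\theta$.

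For fixed $\mu$, (\ref{arnold}) is an integrable system plus $\epsilon$
times a fixed trigonometric polynomial. In the time-periodic case the
theorem gives orbits of unbounded velocity. In the autonomous case it
applies, through the principle of Maupertuis, to the geodesic flow of the
metric
$$
\Big(1+\epsilon(1-\cos q)
\big(1-\mu(\cos\theta_1+\cos\theta_2+\cos\theta_3)\big)\Big)
\big(dq^2+|d\theta|^2\big)
$$
on $\Tm^4$. For each $\epsilon>0$, a single geodesic accumulates on all the
unit vectors tangent to $\{q=0\}$.

\subsection{}\label{hyp}
Theorem \ref{example} follows from a general statement which involves no
small parameter. Let $H$ be an analytic Hamiltonian on
$T^*(\Tm\times\Tm^n)$. We study the shell $\{H=0\}$ under three assumptions.

\st{Convexity}
We have $\partial_p^2H>0$ and $H=h(I)+O(q^2+p^2)$. The function $h$ is
convex, $\Sigma=\{h=0\}$ is a regular level, and $h''$ is positive definite
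on the tangent spaces of $\Sigma$.

\st{Reversibility}
$H$ is invariant under $R(q,\theta,p,I)=(-q,-\theta,p,I)$.

\st{Whiskers}
There is a $C^\infty$ function $S(q,\theta,J)=O(q^2)$, defined for $q$ in a
neighborhood of $[-\pi,\pi]$, $\theta\in\Tm^n$ and $J\in\Rm^n$, such that
$$
H=h(J)\quad\text{and}\quad \partial_pH=q\,\lambda(q,\theta,J),
\quad\lambda>0,
$$
at the point $(q,\theta,\partial_qS,J+\partial_\theta S)$. The functions $S$
and $\partial_JS$ are analytic in $\theta$. The maps
$J\mapsto J+\partial_\theta S$ and $\theta\mapsto\theta+\partial_JS$ are
diffeomorphisms of $\Rm^n$ and $\Tm^n$ respectively.
\vs

The last assumption says that the unstable manifold of the torus
$T_J=\{q=p=0,\ I=J\}$ is a graph up to $q=\pi$. The stable manifold is then
the graph associated with
$$
S^s(q,\theta,J)=-S(-q,-\theta,J).
$$
Let $T^u_J$ be the trace of the first graph on $q=\pi$, and $T^s_J$ the trace
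of the second on $q=-\pi$. These two tori lie in the same section. We say
that the separatrix of $T_J$ is \emph{doubled} if $T^u_J=T^s_J$.

\subsection{}\label{main}
The frequency of $T_J$ is $\omega(J)=\nabla h(J)$. We call $J$ resonant if
$k\cdot\omega(J)=0$ for some $k\in\Zm^n\setminus\{0\}$. Let
$$
\ell(\theta,J)=\lambda(0,\theta,J)=\sum_k\hat\ell_k(J)e^{ik\cdot\theta}
$$
be the normal rate of expansion. Its averages along the orbits of $T_J$ are
the normal Lyapunov exponents. The following condition requires that these
exponents depend on each resonant angle.
\begin{quote}
(L)\quad If $k\in\Zm^n\setminus\{0\}$ and $k\cdot\omega(J)=0$, then
$\hat\ell_{jk}(J)\neq0$ for some integer $j\geq1$.
\end{quote}

\st{Theorem}
\emph{Assume that $n\geq3$. Let $\mR$ be a connected open subset of $\Sigma$
on which {\rm (L)} holds and no separatrix is doubled. Let
$(V_i)_{i\geq1}$ be open sets meeting $\bigcup_{J\in\mR}T_J$. Then there are
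an orbit $X(t)$ in $\{H=0\}$ and an increasing sequence $t_i\lto\infty$ such
that $X(t_i)\in V_i$.}
\vs

A doubled separatrix is an invariant Lagrangian graph. The set $\mR$ thus
plays the role of a Birkhoff region of instability. Nothing is assumed on the
size of the splitting, on its rank, or on the shape of the set of homoclinic
orbits.

\subsection{}
Let us compare these statements with earlier work. Generic diffusion was
obtained in the a priori unstable case in \cite{CY,DLS,B2}, among others, and
for smooth convex nearly integrable systems in \cite{BKZ,KZ,CX}. A recent
preprint of Gulkanov \cite{G} treats residual sets of analytic perturbations.
These generic results do not decide the case of a prescribed perturbation
such as (\ref{arnold}). In the variational treatment of Arnold's example by
Bessi \cite{Be}, $\mu$ is still exponentially small, and in the analytic
examples of Zhang \cite{Z} the perturbation is adapted to $\epsilon$. The
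problems raised by larger values of $\mu$ are discussed in \cite{L,S,LMS}.
They can be overcome for special frequencies, for instance in systems with
three time scales \cite{GGM}.

Our proof is geometric rather than variational. It uses the separatrix map
\cite{T}, and a form of the scattering relation of \cite{DLS,GLS}. The study
of the boundary of an accessible set goes back to Birkhoff; see \cite{GT} for
its use on a cylinder. Testing such a set at the points where it has an
exterior ball is the method of Bony \cite{Bo}. The estimate of a single
harmonic of the splitting in \ref{split} is in the spirit of Sauzin \cite{S}.
The new ingredient is the constraint on Lyapunov exponents, Proposition
\ref{key}.

The results have limits. We use the fact that all the tori $T_J$ persist. The
argument does not cover $n=2$, and it gives no estimate of the times $t_i$.
The orbits we find accumulate on a cylinder, and the question of transitivity
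on the whole energy shell is not settled here.

\subsection{}
Section \ref{sep} describes the passage near the cylinder. In section
\ref{acc} we define the set of tori accessible from an open set. Section
\ref{chan} provides the substitute for transversality, and Theorem \ref{main}
is proved in section \ref{proof}. Its hypotheses are checked for
(\ref{arnold}) in section \ref{ex}.

\section{The separatrix map}\label{sep}

We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ when moreover
$b\lesssim a$. For functions of an angle and an action, $\nabla$ is the
gradient in the angle.

\subsection{}\label{coord}
The relations
$$
p=\partial_qS+y^u,\qquad I=J^u+\partial_\theta S,\qquad
\varphi^u=\theta+\partial_JS,
$$
where $S$ is evaluated at $(q,\theta,J^u)$, define symplectic coordinates
$(q,\varphi^u,y^u,J^u)$. Replacing $S$ by $S^s$, we obtain coordinates
$(q,\varphi^s,y^s,J^s)$, and
$(\varphi^s,y^s,J^s)=(-\varphi^u,y^u,J^u)\circ R$. Expressing $\lambda$ in
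terms of $\varphi^u$ and setting
$\lambda^s(q,\varphi,J)=\lambda(-q,-\varphi,J)$, we have
\begin{equation}\label{nf}
H=h(J^u)+qy^u\lambda+O\big((y^u)^2\big)
 =h(J^s)-qy^s\lambda^s+O\big((y^s)^2\big).
\end{equation}
The two systems of coordinates coincide on $q=0$.

We use the section $\Pi=\{q=\pi,\ H=0,\ \partial_pH>0\}$. It projects
diffeomorphically on an open set of the space of $(\theta,I)$. It carries
two systems of symplectic coordinates: the \emph{unstable coordinates}
$(\varphi^u,J^u)$, computed with $q=\pi$, and the \emph{stable coordinates}
$(\varphi^s,J^s)$, computed with $q=-\pi$. For $J\in\Sigma$ we have
$T^u_J=\{J^u=J\}$ and $T^s_J=\{J^s=J\}$.

An \emph{unstable line} of $T^u_J$ is a curve
$\varphi^u=\varphi_0+t\omega(J)$. \emph{Stable lines} are defined in the same
way, and $R$ exchanges the two kinds of lines. We set
$$
g=h(J^s).
$$
The zero set of $g$ is the union of the tori $T^s_J$, $J\in\Sigma$, and the
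stable lines are the orbits of the Hamiltonian flow of $g$ on this set. When
we write $g(\varphi,J)$, the arguments are the \emph{unstable} coordinates.

The convexity assumption implies
\begin{equation}\label{convex}
\omega(J')\cdot(J-J')<0\quad\text{for all distinct }J,J'\in\Sigma.
\end{equation}
In particular $\omega/|\omega|$ is injective on $\Sigma$. It also implies that
each resonance $\Sigma_k=\{J\in\Sigma: k\cdot\omega(J)=0\}$ is a regular
hypersurface of $\Sigma$, since $k$ is tangent to $\Sigma$ there and
$k\cdot h''k>0$. Non-resonant points are therefore dense.

\subsection{}\label{lines}
\textsc{Lemma : }
\emph{Let $J,J'\in\Sigma$. If a stable line of $T^s_{J'}$ has a contact of
infinite order with $T^u_J$, then it is contained in $T^u_J$ and $J'=J$. This
does not happen when $J$ is a non-resonant point of $\mR$.}

\st{Proof}
The line and the torus are analytic, which gives the inclusion. Along the line
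we then have $J+\partial_\theta S=J'+\partial_\theta S^s$, so
$(J-J')\cdot\dot\theta$ is the derivative of a bounded function. Since
$\theta(t)=t\omega(J')+O(1)$, (\ref{convex}) gives $J=J'$. If $J$ is not
resonant, the line is dense in $T^s_J$, and the separatrix is doubled.\fin

\subsection{}\label{sign}
For $J,J'\in\Sigma$, the points of $T^u_J\cap T^s_{J'}$ correspond to the
critical points of the multivalued function
$$
M_{J,J'}(\theta)=S(\pi,\theta,J)-S^s(-\pi,\theta,J')+(J-J')\cdot\theta .
$$
\textsc{Lemma : }
\emph{Let $z$ correspond to a local extremum of $M_{J,J'}$, not necessarily
strict. If the stable line through $z$ is not contained in $T^u_J$, then $g$
takes both signs in each neighborhood of $z$ in $T^u_J$.}

\st{Proof}
Write $M=M_{J,J'}$ and use the coordinates $(\theta,I)$. The momenta of the two
tori differ by $\nabla M$, and $g$ vanishes on $T^s_{J'}$. Hence
$g=Y\cdot\nabla M$ on $T^u_J$, where $Y(\theta)$ is the mean of
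$\partial_Ig$ on the segment joining the two tori. At the critical points of
$M$, $Y$ is the velocity of the stable line. If $g$ had a constant sign, in the
weak sense, near $z$, then $M$ would be monotone along $Y$. A piece of the orbit
of $Y$ through $z$ would then consist of local extrema of $M$. It would be a
piece of the stable line contained in $T^u_J$, and Lemma \ref{lines} would give
a contradiction.\fin

\subsection{}\label{passage}
\textsc{Proposition : }
\emph{Let $z\in\Pi$ have stable coordinates $(\varphi,J)$, with $J$ in a given
compact set and $E=-h(J)$ positive and small. Then the orbit of $z$ returns to
$\Pi$ at a point $P(z)$, after a time $T\asymp\log(1/E)$ which is continuous in
$z$. The unstable coordinates $(\varphi',J')$ of $P(z)$ satisfy
$h(J')=O(E)$ and
$$
\varphi'=\varphi+T\omega(J)+O(ET^2),\qquad
J'=J-A_0\int_0^T\nabla\ell\big(\varphi+t\omega(J),J\big)\,dt+O(E),
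$$
with a number $A_0\asymp E$.}

\st{Proof}
For fixed $(q,\theta,I)$, the increasing function $p\mapsto\partial_pH$ takes
the value $q\lambda$ where $y^u=0$ and the value $-q\lambda^s$ where $y^s=0$.
It follows that
$$
y^s-y^u=q\,w(q,\theta,I)
$$
with a smooth positive function $w$. Let $\ell^s(\varphi,J)=\ell(-\varphi,J)$.
At first order in $(q,p)$ we have $\dot y^u=-\ell y^u$ and
$\dot y^s=\ell^sy^s$. On $\{y^u=0\}$ we have $y^s=qw$ and $\dot q=q\lambda$.
Differentiating, we obtain at $q=0$
\begin{equation}\label{cohom}
\ell^s-\ell=\omega\cdot\nabla\log w .
\end{equation}
The function $A=y^uy^s/w$ therefore satisfies
$\dot A=A\cdot O(|y^u|+|y^s|)$.

The orbit starts at $q=-\pi$ with $y^s\asymp E$ and $y^u\asymp1$, and these two
functions remain positive. Denote by $(\varphi(t),y(t),J(t))$ the stable
coordinates while $q\leq0$ and the unstable ones while $q\geq0$. They are
continuous, $y=\min(y^u,y^s)$, and
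$$
A=|q|y+y^2/w .
$$
We argue as long as $q\leq\pi$, $y\leq1$ and $|J(t)-J|\leq1$. The estimates will
show that the last two conditions persist. Since $\partial_p^2H>0$, we have
$\dot q\asymp|q|+y\asymp y^u+y^s$, and so $d\log A/dq$ is bounded. Thus
$A\asymp E$, and
$$
y\asymp\frac{E}{|q|+\sqrt E},\qquad \dot q\asymp|q|+\sqrt E .
$$
This gives $T\asymp\log(1/E)$, $\int|q|\,dt=O(1)$ and $\int y^2dt=O(E)$. It also
gives $h(J')=O(E)$, by (\ref{nf}).

Let $A_0$ be the value of $A$ at $q=0$, so that $A=A_0+O(E|q|)$. By (\ref{nf}),
$$
\dot\varphi=\omega(J(t))+O(E),\qquad
\dot J=-A_0\nabla\ell(\varphi(t),J(t))+O(E|q|+y^2),
$$
with $\ell^s$ in place of $\ell$ while $q\leq0$. Hence $J(t)=J+O(ET)$ and
$\varphi(t)=\varphi+t\omega(J)+O(ET^2)$. We insert this in the second equation
and integrate. By (\ref{cohom}), replacing $\ell^s$ by $\ell$ changes the
integral along the line by $O(1)$.\fin

\section{Accessible tori}\label{acc}

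\subsection{}\label{defC}
Let $U$ be an open subset of $\{H=0\}$. Let $\mU$ be the set of points of $\Pi$
which lie on the forward orbit of a point of $U$. It is open, and $P$ maps
$\mU$ into $\mU$ where it is defined. We set
$$
\mathcal O=\{J\in\Sigma:\ \mU\cap T^s_J\neq\emptyset\},\qquad
C=\overline{\mathcal O}.
$$
The set $\mathcal O$ is open in $\Sigma$. Our aim is to prove that $C$ contains
$\mR$ as soon as it meets $\mR$.

A \emph{segment} of $T^u_J$ is a curve $\varphi^u=\varphi_1+sv$, $0\leq s\leq1$,
with $v\in\Rm^n$. We call it \emph{shadowed} if, for each $\delta>0$, there is a
path in $\mU$ which stays within $\delta$ of the segment and whose two ends are
within $\delta$ of the respective ends of the segment. A limit of shadowed
segments is shadowed.

\subsection{}\label{shadow}
\textsc{Lemma : }
\emph{If $J\in C$, all the segments of unstable lines of $T^u_J$ are shadowed.
If $J\in\mathcal O$ is not resonant, then all the sufficiently short segments of
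$T^u_J$ are shadowed, whatever their direction.}

\st{Proof}
By density, it is enough to consider a non-resonant $J\in\mathcal O$. Write
$\omega=\omega(J)$. There are $\varphi_0$ and $\eta_0>0$ such that $\mU$
contains the points with stable coordinates
$$
(\varphi_0+sv,\ J-\eta\omega),\qquad
0\leq s\leq1,\quad 0<\eta\leq\eta_0,\quad |v|\leq\eta_0 .
$$
For these points $E\asymp\eta$. The return time $T(s,\eta)$ is continuous and
tends to infinity as $\eta\to0$. When $T$ is large, the image by $P$ has
unstable coordinates $(\varphi_0+sv+T\omega,J)+o(1)$. Choose a large $T_1$ such
that $\varphi_0+T_1\omega$ is close to the initial point of the segment.

For a segment of direction $L\omega$, $L>0$, we take $s=0$ and an interval of
values of $\eta$ on which $T$ goes from $T_1$ to $T_1+L$ without leaving
$[T_1,T_1+L]$. For a short segment of direction $v$, we note that the level
$\{T=T_1\}$ separates the top from the bottom of a rectangle
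$[0,1]\times[\eta_1,\eta_0]$. Each neighborhood of this level therefore contains
a path from $s=0$ to $s=1$. In both cases the image by $P$ is the required
path.\fin

\subsection{}\label{cross}
\textsc{Lemma : }
\emph{$\iota.$ Let $Q$ be the identity or the map $P$. Assume that $Q$ is
defined near a shadowed segment, and that $g\circ Q$ has opposite signs at its
ends. Then the segment contains a point $z$ such that $J^s(Q(z))\in C$.}

\emph{$\iota\iota.$ Let $J\in C$. If $h(J^u)$ has opposite signs at the ends of
a segment of a stable line of $T^s_J$, then this segment contains a point where
$J^u\in C$.}

\st{Proof}
Each shadowing path close enough to the segment contains a zero of $g\circ Q$.
Its image by $Q$ belongs to $\mU$, and so its coordinate $J^s$ belongs to
$\mathcal O$. We obtain $\iota$ by passing to the limit. For $\iota\iota$, we
apply $\iota$ to the image of the segment by $R$, which is shadowed by Lemma
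\ref{shadow}.\fin

\section{Channels}\label{chan}

The function $g$ is smooth, but in general not analytic, because the whiskers
need not depend analytically on the frequency. We show that it nevertheless has
well behaved zeros, uniformly over a piece of any given set of actions.

\subsection{}
Let $N\subset\Sigma$ and $(\varphi_0,J_0)\in\Tm^n\times N$. Given a small ball
$D$ around $0$ in $\omega(J_0)^\perp$, a small number $\tau$ and a small
neighborhood $W$ of $J_0$ in $\Sigma$, we consider for $J\in W$ the box
$$
\varphi=\varphi_0+x+s\,\omega(J),\qquad x\in D,\quad|s|<\tau .
$$
We call it a \emph{channel over $N$}, centered at $(\varphi_0,J_0)$, if there
are an odd integer $m$, a smooth function $s_0(x,J)$ with $|s_0|<\tau/4$, and a
smooth function $\Phi(\varphi,J)$ without zeros, such that the following holds
for $J\in N\cap W$, with $u=s-s_0(x,J)$:
\begin{equation}\label{channel}
g=\Phi\,u^m,\qquad\text{and, if $m>1$,}\quad
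\partial_Jg\cdot\nabla u\neq0\ \text{ where }u=0 .
\end{equation}
Notice that $\omega(J)\cdot\nabla u=1$. The hypersurface
$\Gamma_J=\{u=0\}\subset\Tm^n$ is the \emph{branch} of the channel. We always
shrink a channel so that these properties hold on a slightly larger one. All
the estimates are then uniform.

\subsection{}\label{exist}
\textsc{Lemma : }
\emph{Assume that, for $J\in N$, no stable line is contained in $T^u_J$. Let
$G\subset\Tm^n$ be open. Assume that, for some $J\in N$, $g(\cdot,J)$ takes both
signs on a segment of an unstable line contained in $G$. Then there is a channel
over $\overline N$ centered at a point of $G\times N$.}

\st{Proof}
We first fix this point $J$. The function $g(\cdot,J)$ has no zero of infinite
order. Indeed, along the flow of $g$ starting at such a zero we would have
$|\dot J(t)|\lesssim|J(t)-J|+|t|^j$ for all $j$. The stable line would have a
contact of infinite order with $T^u_J$, which Lemma \ref{lines} excludes.

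Next, the restriction of $g$ to almost every unstable line has only zeros of
finite order. To see this, use local coordinates $(x,s)$ as above, and consider
a point where all the $\partial_s^ig$, $i\geq0$, vanish. Choose a derivative
$\partial_s^i\partial_x^\beta g$ which does not vanish there, with $|\beta|$
minimal. Remove one derivative in $x$, and call $\chi$ the resulting function.
At the point we have $\chi=\partial_s\chi=0$ and $d\chi\neq0$. So $x$ is a
critical value of the projection of the hypersurface
$\{\chi=0,\ d\chi\neq0\}$. There are countably many functions $\chi$, and the
claim follows from Sard's theorem.

Moving the given segment slightly, we find a zero of finite odd order along an
unstable line. Among all such zeros in $G\times N$, choose one,
$(\varphi_0,J_0)$, whose order $m$ is minimal. On a small box around it,
$\partial_s^mg$ does not vanish, $g$ has opposite signs at $s=\pm\tau$, and
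$\partial_s^{m-1}g$ has a unique zero $s_0(x,J)$. For each $x$ and each
$J\in N\cap W$, the function $s\mapsto g$ has a zero of odd order, at most $m$.
By minimality this order is $m$, and so the zero is $s_0(x,J)$. Taylor's formula
gives $g=\Phi u^m$, where $\Phi$ is a positive weighted integral of
$\partial_s^mg$. The identity extends to $\overline N\cap W$ by continuity.

Suppose finally that $m>1$. On $\Gamma_{J_0}$ the Hamiltonian vector field of
$g$ is $(\partial_Jg,0)$. If it were everywhere tangent to $\Gamma_{J_0}$, a
piece of a stable line would be contained in $T^u_{J_0}$. So the second
condition in (\ref{channel}) holds at some point of $\Gamma_{J_0}$, and we take
a smaller box centered at this point.\fin

\subsection{}\label{flow}
\textsc{Lemma : }
\emph{Given a channel, let $J_*\in N\cap W$ and let $\rho>0$ be small. Let
$z=(\varphi,J)$ satisfy $g(z)=0$ and $|J-J_*|\leq\rho$, with $\varphi$ in the
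box. Then a segment of the stable line through $z$ can be parametrized by
$r\in[-\rho,\rho]$, with $z$ at $r=0$, in such a way that its unstable
coordinates satisfy
\begin{gather*}
\varphi(r)-\varphi=O(\rho^{1/m}),\qquad
J(r)-J=O\big(|r|+\rho^{1+1/m}\big),\\
h(J(r))=h(J)+r+O\big(\rho^{1+1/m}\big).
\end{gather*}
The parametrization does not depend on $\rho$, and the constants depend only on
the channel.}

\st{Proof}
We evaluate $u$ and $\Phi$ at $J_*$. Since $g(z)=0$, we have
$u(\varphi)=O(\rho^{1/m})$. The flow of $g$ satisfies
$$
\dot\varphi=\partial_Jg,\qquad
\dot J=-m\Phi u^{m-1}\nabla u+O\big(|u|^m+|J-J_*|\big).
$$
Fix a large constant $L$. For $|t|\leq L\rho^{1/m}$, the quantities
$\varphi(t)-\varphi$ and $u$ are $O(\rho^{1/m})$, and Gronwall's lemma gives
$J(t)-J_*=O(\rho)$. Set
$$
r(t)=-\int_0^tm\Phi u^{m-1}\,dt' .
$$
The integrand has a constant sign because $m$ is odd. Moreover
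$|r(t)|\gtrsim|t|^m$, with a constant independent of $L$. This is clear if
$m=1$, and if $m>1$ it follows from $|\dot u|\gtrsim1$, which is the second
condition in (\ref{channel}). So $r$ covers $[-\rho,\rho]$ if $L$ is large
enough. Finally
$$
J(t)=J+r(t)\nabla u(\varphi)+O(\rho^{1+1/m}),
$$
and we conclude with $\omega(J_*)\cdot\nabla u=1$.\fin

\section{Barriers and resonances}\label{proof}

\subsection{}\label{key}
We call $\nu\in\Rm^n$ a \emph{normal} to $C$ at $J_*\in C$ if there is a
constant $K_*$ such that
\begin{equation}\label{normal}
\nu\cdot(J-J_*)\leq K_*|J-J_*|^2\qquad\text{for all $J\in C$ near $J_*$.}
\end{equation}
\textsc{Proposition : }
\emph{Given two channels, possibly equal, there is a constant $K$ with the
following property. Let $J_*\in C$ be a point at which both satisfy
{\rm(\ref{channel})}, and let $\nu$ be a unit normal at $J_*$. There is a time
$T_*$ such that
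$$
\int_0^T\nu\cdot\nabla\ell\big(-\varphi_1+t\omega(J_*),J_*\big)\,dt\ \geq\ -K
$$
whenever $T\geq T_*$, $\varphi_1$ is on the first branch, and
$\varphi_2=-\varphi_1+T\omega(J_*)$ is on the second.}
\vs

The time $T_*$ depends on $J_*$ and $K_*$. It is essential that $K$ does not.

\st{Proof}
We shall build a heteroclinic orbit with two loops, which spends about the time
$T$ near $T_{J_*}$ between them. All the implied constants depend only on the
channels. Write $\omega_*=\omega(J_*)$.

The point $z_1=(\varphi_1,J_*)$ is the only zero of $g$ on a short segment of
its unstable line, and $g$ changes sign there. By Lemmas \ref{shadow} and
\ref{cross}, $J_1=J^s(z_1)$ belongs to $C$. We follow the stable line through
$z_1$. Lemma \ref{flow}, applied with $\rho=|r|$, shows that for small $r<0$
$$
E(r):=-h(J(r))\asymp|r|,\qquad J(r)=J_*+O(E),\qquad
\varphi(r)=\varphi_1+O(E^{1/m}).
$$
Let $z(r)$ be the image of this curve by $R$. It is a piece of an unstable line
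of $T^u_{J_1}$, so its segments are shadowed. Its \emph{stable} coordinates are
$(-\varphi(r),J(r))$.

The return time $T(r)$ of $z(r)$ is continuous and comparable to $\log(1/|r|)$.
If $T$ is large, there is an interval of values of $r$ on which $T(r)-T$ goes
from $-\tau/2$ to $\tau/2$ without leaving $[-\tau/2,\tau/2]$. Here $\tau$ refers
to the second channel. On this interval $E$ is exponentially small in $T$, and
Proposition \ref{passage} gives the unstable coordinates of $P(z(r))$:
\begin{align*}
\varphi'&=\varphi_2+(T(r)-T)\,\omega_*+o(1),\\
J'&=J_*-A_0\int_0^T\nabla\ell(-\varphi_1+t\omega_*,J_*)\,dt+O(E),
\qquad A_0\asymp E.
\end{align*}
By (\ref{channel}), $g\circ P$ has opposite signs at the ends of the interval.
Lemma \ref{cross} provides a value of $r$ for which $z=P(z(r))$ lies on a torus
$T^s_{J_2}$ with $J_2\in C$.

We now apply Lemma \ref{flow} to $z$ in the second channel, with $\rho=ET^2$. Its
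error term is $o(E)$, and $h(J')=O(E)$. Hence $h(J^u)$ changes sign along the
stable segment through $z$, and all its zeros satisfy $J^u=J'+O(E)$. By the
second part of Lemma \ref{cross}, $C$ contains a point
$$
J''=J_*-A_0\int_0^T\nabla\ell(-\varphi_1+t\omega_*,J_*)\,dt+O(E).
$$
Since $|J''-J_*|=O(ET)$, (\ref{normal}) gives $\nu\cdot(J''-J_*)\leq E$ for large
$T$. It remains to divide by $A_0$.\fin

\subsection{}\label{reswall}
Let $B=\mR\cap\partial C$, the boundary being taken in $\Sigma$. Since $C$ is
the closure of an open set, each ball of $\mR$ centered on $B$ meets both the
interior of $C$ and its complement. Such a ball is disconnected by $B$.

\st{Lemma}
\emph{Non-resonant points are dense in $B$.}

\st{Proof}
Otherwise, by Baire's theorem, a nonempty open piece of $B$ is contained in a
single resonance $\Sigma_k$, with $k$ primitive. There is then a small ball in
which $C$ is exactly one of the two closed sides of $\Sigma_k$. In this ball,
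choose $J_*\in\Sigma_k$ whose only resonances are the multiples of $k$. One of
the vectors $\pm h''(J_*)k$, suitably normalized, is a unit normal $\nu$ at
$J_*$, and $k\cdot\nu\neq0$.

The function $M=M_{J_*,J_*}$ is single valued. It is not constant, since the
separatrix is not doubled. We view $\psi^u=k\cdot\varphi^u$ on $T^u_{J_*}$ and
$\psi^s=k\cdot\varphi^s$ on $T^s_{J_*}$ as circle valued functions of $\theta$.
Their levels are the closures of the unstable and of the stable lines.

\emph{Each level of $\psi^u$ or $\psi^s$ contains a global minimum and a global
maximum of $M$.} Suppose not, and cut $\Tm^n$ along the offending level. On the
resulting compact band, $k\cdot\theta$ is single valued, and one of the two
extreme values of $M$ is reached only in the interior. Take a non-resonant
$J\in\mathcal O$ close to $J_*$. The function $s\mapsto h(J+sk)$ is strictly
convex near $0$, and has a small nonzero derivative at $0$. So it has a second
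small zero $s$, where the derivative has the opposite sign. The point $J'=J+sk$
is on the other side of $\Sigma_k$, and $J'\notin C$. The function $M_{J,J'}$ is
uniformly close to $M$ on the band, so it has an interior extremum. By Lemmas
\ref{lines} and \ref{sign}, $g$ has opposite signs at the ends of arbitrarily
short segments of $T^u_J$ converging to a point of $T^s_{J'}$. Lemmas
\ref{shadow} and \ref{cross} give $J'\in C$, a contradiction.

It follows that no stable line is contained in $T^u_{J_*}$, for $M$ would be
constant on a level of $\psi^s$. By Lemma \ref{sign}, $g(\cdot,J_*)$ takes both
signs arbitrarily close to each level of $\psi^u$. The levels where it takes a
positive value thus form an open and dense set, and so do those where it takes a
negative value. On a level which belongs to both sets, $g$ changes sign along
each line. By Lemma \ref{exist} with $N=\{J_*\}$, the levels which meet the branch
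of some channel form an open and dense set.

For a dense set of $\psi$, both levels $\psi$ and $-\psi$ meet branches. Take
$\varphi_1$ on a branch in the level $-\psi$. The line starting at $-\varphi_1$
is equidistributed in the level $\psi$, and meets the other branch at
arbitrarily large times. By Proposition \ref{key}, the mean of
$\nu\cdot\nabla\ell$ on this level is nonnegative. This mean equals
$$
\sum_{j\in\Zm}ij\,(k\cdot\nu)\,\hat\ell_{jk}(J_*)\,e^{ij\psi}.
$$
It is a continuous function of $\psi$ with zero integral, so it vanishes
identically. This contradicts (L).\fin

\subsection{}\label{ineq}
\textsc{Lemma : }
\emph{If $B$ is not empty, there are an open set $W$ meeting $B$ and a constant
$K$ with the following property. For each $J\in B\cap W$ there is a unit vector
$\nu$ orthogonal to $\omega(J)$ such that}
\begin{equation}\label{fourier}
|k\cdot\nu|\,|\hat\ell_k(J)|\leq K\,|k\cdot\omega(J)|
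\qquad\text{for all }k\in\Zm^n.
\end{equation}

\st{Proof}
Let $N$ be the set of non-resonant points of $B$. For $J\in N$, no stable line is
contained in $T^u_J$. By Lemma \ref{sign} at a minimum of $M_{J,J}$, $g$ takes
both signs on $T^u_J$, and hence on each of its lines. By Lemmas \ref{exist} and
\ref{reswall}, there is a channel over $B$ centered at a non-resonant $J_0$. The
linear flow of frequency $\omega(J_0)$ is minimal. After shrinking $W$, there is
therefore a time $L$ such that, for $J\in W$, each line of frequency $\omega(J)$
meets $\Gamma_J$ and $-\Gamma_J$ during each interval of length $L$.

Suppose first that $C$ has a unit normal $\nu$ at $J\in B\cap W$. Moving the ends
of a segment by times at most $L$, we deduce from Proposition \ref{key} that
$$
b_T(\varphi):=\int_0^T\nu\cdot\nabla\ell(\varphi+t\omega(J),J)\,dt\geq-K
$$
for all $\varphi$ and all large $T$, with a new constant $K$ independent of $J$.
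The function $b_T$ has zero mean, so the mean of $|b_T|$ is at most $2K$. This
bounds its Fourier coefficients:
$$
|k\cdot\nu|\,|\hat\ell_k(J)|\,
\Big|\int_0^Te^{itk\cdot\omega(J)}dt\Big|\leq2K .
$$
The upper limit of the last factor as $T\to\infty$ is $2/|k\cdot\omega(J)|$,
possibly infinite. This proves (\ref{fourier}).

Since (\ref{fourier}) is a closed condition on $(J,\nu)$, it remains to see that
unit normals orthogonal to $\omega$ exist at a dense set of points of $B$. Let
$J'\in\Sigma\setminus C$ be close to a given point of $B$, and let $J_*$ be a
point of $C$ nearest to $J'$ in $\Rm^n$. Then $J_*\in B$ and
$(J'-J_*)\cdot(J-J_*)\leq|J-J_*|^2/2$ on $C$. Since
$\omega(J_*)\cdot(J-J_*)=O(|J-J_*|^2)$ on $\Sigma$, the projection of $J'-J_*$ on
$\omega(J_*)^\perp$ is a nonzero normal.\fin

\subsection{}\label{empty}
\textsc{Proposition : }
\emph{If $n\geq3$, the set $B$ is empty.}

\st{Proof}
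Suppose not, and cover the unit sphere by finitely many closed sets of diameter
at most $1/2$. For each of them, consider the set of $J\in B\cap W$ for which it
contains a vector $\nu$ as in Lemma \ref{ineq}. These sets are closed and cover
$B\cap W$, so one of them has an interior point $J_1$ relative to $B$. Let
$\nu_1$ be a corresponding vector. At all the points of $B$ near $J_1$, we can
choose $\nu$ with $|\nu-\nu_1|\leq1/2$.

A closed and totally disconnected set cannot disconnect a ball of dimension at
least two \cite[Chapter IV]{HW}. Since $\dim\Sigma=n-1\geq2$, each neighborhood of
$J_1$ contains a connected subset $B'$ of $B$ with two distinct points. Let
$e_1\neq e_2$ be the values of $\omega/|\omega|$ at these points. The hyperplane
$(e_1+e_2)^\perp$ contains $e_1-e_2$, and it passes close to $\nu_1$ if the
neighborhood is small. It thus contains a unit vector $v$ such that
$|v-\nu_1|<1/4$ and $v\cdot(e_1-e_2)\neq0$. The numbers $v\cdot e_1$ and
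$v\cdot e_2$ then have opposite signs. The same holds for some $k\in\Zm^n$ whose
direction is within $1/4$ of $\nu_1$.

By connectedness, $k\cdot\omega(J)=0$ at some $J\in B'$. At this point
$k\cdot\nu\neq0$, so (\ref{fourier}) gives $\hat\ell_{jk}(J)=0$ for all $j\geq1$.
This contradicts (L).\fin

\subsection{}
\textsc{Proof of Theorem \ref{main} : }
Call an open subset $U$ of $\{H=0\}$ \emph{good} if the associated set
$\mathcal O$ meets $\mR$. In this case $\mathcal O\cap\mR$ is dense in $\mR$, by
Proposition \ref{empty}. Given $V_i$, we can thus find a non-resonant
$J\in\mathcal O\cap\mR$ such that $T_J$ meets $V_i$. The orbit of some point
$z\in U$ passes through $T^s_J$. It then accumulates on the whole of $T_J$, and
enters $V_i$ at an arbitrarily large time $t_i$. Every neighborhood of $z$ is
good. We choose one whose closure is compact, contained in $U$, and sent into
$V_i$ at time $t_i$.

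Starting with the whole shell, we obtain by induction a decreasing sequence of
compact sets. Any point of their intersection has the required orbit.\fin

\section{The example of Arnold}\label{ex}

We now prove Theorem \ref{example}. After dividing the momenta by
$\sqrt\epsilon$ and $H_\epsilon-e$ by $\epsilon$, we obtain
$$
H=h(I)+\frac{p^2}{2}-(1-\cos q)\,a(\theta),\qquad a=1-\mu f,
$$
where $h''$ is the identity or $\mathrm{diag}(0,1,\dots,1)$. The level $\Sigma$ is
a sphere or a paraboloid, so it is connected. Convexity and reversibility are
clear. The parameters $\epsilon$ and $e$ only affect the range of the frequency
$\omega=\omega(J)$. All the constants below depend on $f$ alone, and are
\emph{uniform in $\omega\in\Rm^n$}.

\subsection{}\label{fixed}
We first construct the unstable manifolds on a complex domain. Let
$$
\sigma=\min_{k\in F}|k\cdot\omega|,\qquad c_0=\min(1,1/\sigma),\qquad
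y_0=\arccos c_0 ,
$$
with $c_0=1$ if $\sigma=0$. For $t\leq0$, the unperturbed separatrix is
$q_0(t)=4\arctan(ze^t)$. We let the complex parameter $z$ be of one of two kinds.
\begin{itemize}
\item[(a)] $|\mathrm{Re}\,z|<11/10$ and $|\mathrm{Im}\,z|<1/10$. We then set $c=1$.
\item[(b)] $z$ is in a sufficiently small neighborhood of a point $e^{iy}$, with
$|y|\leq y_0$. We then set $c=\cos y$.
\end{itemize}
In both cases, either $c=1$ or $c\sigma\geq1$. Moreover
$$
|1+z^2e^{2t}|\asymp\rho(t):=\min(1,c+|t|).
$$
The function $\zeta=e^t/(1+z^2e^{2t})$ solves $\ddot\zeta=\zeta\cos q_0$, and
$$
|\zeta|\asymp e^t/\rho,\qquad 1-\cos q_0=8z^2\zeta^2,\qquad
\sin q_0=O(e^t/\rho^2).
$$
We look for an orbit $q=q_0+\xi$, $\theta=\varphi+t\omega+\chi$, with
$|\mathrm{Im}\,\varphi|<2$, such that $\xi(0)=0$ and $(\xi,\chi)$ decays at
$-\infty$. Setting
$$
X=a(\theta)\sin q-\sin q_0-\xi\cos q_0,\qquad Y=(1-\cos q)\nabla a(\theta),
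$$
the equations of motion read $I(t)=J+\int_{-\infty}^tY$ and
\begin{equation}\label{integral}
\xi(t)=-\zeta(t)\int_t^0\zeta(s)^{-2}\int_{-\infty}^s\zeta X\ ds,\qquad
\chi(t)=h''\int_{-\infty}^t\int_{-\infty}^sY\ ds .
\end{equation}
For $\alpha\in[1/4,3/4]$ we use the norm $\sup_{t\leq0}(|\xi|+|\chi|)/\beta$,
where
$$
\beta(t)=e^{\alpha t}\big(c/\rho(t)\big)^{1/2}\leq1 .
$$
\textsc{Lemma : }
\emph{For small $\mu$, {\rm(\ref{integral})} has a solution of norm $O(\mu)$,
which is unique in a ball of fixed radius. It does not depend on $\alpha$, and it
is holomorphic in $(z,\varphi,\mu)$.}

\st{Proof}
Treating $|t|\leq1$ and $|t|\geq1$ separately, one checks that
$$
\int_{-\infty}^t\frac{|\zeta|\beta}{\rho^2}\lesssim\frac{e^t\beta}{\rho^2},\qquad
\int_t^0e^{-s}\beta\,ds\lesssim e^{-t}\beta\rho,\qquad
\int_{-\infty}^t\frac{\beta}{\rho^2}\lesssim\frac{\beta}{\rho},\qquad
\int_{-\infty}^t\frac{\beta}{\rho}\lesssim\beta .
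$$
The integral operators in (\ref{integral}) therefore send functions bounded by
$\beta/\rho^2$ to functions of norm $O(1)$. On the ball of radius $\delta$, the
derivatives of $X$ and $Y$ with respect to $(\xi,\chi)$ are
$O((\mu+\delta)/\rho^2)$. So the right hand side of (\ref{integral}) has Lipschitz
constant at most $1/2$ when $\delta$ and $\mu$ are small.

It remains to bound the image of $0$. The corresponding terms are
$$
X_0=-\mu f(\varphi+t\omega)\sin q_0,\qquad
Y_0=-8\mu z^2\zeta^2\,\nabla f(\varphi+t\omega).
$$
We claim that
\begin{equation}\label{first}
\Big|\int_{-\infty}^t\zeta X_0\Big|\lesssim\mu\frac{c\,e^{2t}}{\rho^3}
\leq\mu\frac{e^t\beta}{\rho^2},\qquad
\Big|\int_{-\infty}^tY_0\Big|\lesssim\mu\frac{c\,e^{2t}}{\rho^2}
\leq\mu\frac{\beta}{\rho}.
\end{equation}
This is immediate if $c=1$. Otherwise all the frequencies $k\cdot\omega$, $k\in F$,
are at least $1/c$ in modulus. We then integrate each harmonic by parts, noting
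that a derivative of $\zeta^2$ or of $\zeta\sin q_0$ costs a factor $1/\rho$. Thus
the image of $0$ has norm $O(\mu)$, and the contraction principle applies.
Uniqueness shows that the solutions obtained for different $\alpha$, or for
nearby values of $c$, coincide.\fin

\subsection{}\label{whisk}
\textsc{Lemma : }
\emph{For small $\mu$, the assumption on the whiskers in \ref{hyp} holds.}

\st{Proof}
We use case (a). At $t=0$ we have $q=4\arctan z$, which covers a neighborhood of
$[-\pi,\pi]$, and $\theta=\varphi+\chi(0)$. By Cauchy's estimates the last relation
can be inverted for $|\mathrm{Im}\,\theta|<1$. The initial points of our orbits thus
form an analytic graph over $(q,\theta)$. Letting $t\to-\infty$, we see that $H$
equals $h(J)$ on this graph. We also see that it is Lagrangian, because the
variations of $q,p,I$ tend to zero while those of $\theta$ stay bounded. For $z=0$
the solution is $\xi=\chi=0$, so the graph contains $T_J$. It is therefore given by
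a single valued function $S=O(q^2)$.

The correction $\dot\xi(0)$ is holomorphic in $z$, is $O(\mu)$, and vanishes at
$z=0$. Hence $\partial_qS=2\sin(q/2)+O(\mu|q|)$, and $\lambda>0$.

The action $J$ enters (\ref{integral}) only through $\varphi+t\omega$. A derivative
of $X$ or $Y$ of order $j\geq1$ in $\omega$ is $\mu t^j$ times a function which
vanishes at $q=0$. The power of $t$ is absorbed by a slight decrease of $\alpha$,
and the linearized equation is uniformly invertible for all $\alpha$. Taking
difference quotients, we obtain by induction that the solution is a $C^\infty$
function of $\omega$ for the norm with $\alpha=1/4$. Its derivatives are holomorphic
in $(z,\varphi)$, and the first one is $O(\mu)$. So $S$ has the required regularity,
and $\partial_J\partial_\theta S=O(\mu)$ uniformly. This gives the two
diffeomorphisms.\fin

\subsection{}\label{split}
\textsc{Lemma : }
\emph{For small $\mu>0$, no separatrix is doubled.}

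\st{Proof}
Let $\eta(z,\theta)$ be the value of $I(0)-J$, expressed in terms of $z$ and
$\theta=\theta(0)$. This makes sense in both cases (a) and (b), and
$\eta=\partial_\theta S$ for real $z$. The symmetry $q\mapsto2\pi-q$ corresponds to
$z\mapsto1/z$. If $T^u_J=T^s_J$, the two invariant graphs coincide near $q=\pi$, and
$$
\eta(z,\theta)=\eta(1/z,-\theta)
$$
for real $z$ near $1$. By analytic continuation along the unit circle, this also
holds for $z=e^{iy_0}$.

At the points $z=e^{\pm iy_0}$ we have $c=c_0$ and $Y-Y_0=O(\mu^2\beta/\rho^2)$, so
the integral of $Y-Y_0$ is $O(\mu^2/c_0)$. By (\ref{first}) and Cauchy's estimates,
replacing $\varphi$ by $\theta$ in the integral of $Y_0$ causes an error of the same
size. Since $8z^2\zeta^2=2/\cosh^2(t\pm iy_0)$ and $\nabla f$ is odd, we obtain
$$
\eta(e^{iy_0},\theta)-\eta(e^{-iy_0},-\theta)
=-2\mu\int_{-\infty}^{\infty}
\frac{\nabla f(\theta+t\omega)}{\cosh^2(t+iy_0)}\,dt+O(\mu^2/c_0).
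$$
Choose $k\in\pm F$ with $k\cdot\omega=\sigma$. The $k$-th Fourier coefficient of the
integral is $ik\hat f_k$ times
$$
\frac{\pi\sigma\,e^{\sigma y_0}}{\sinh(\pi\sigma/2)}\ \geq\ \frac1{c_0}.
$$
Indeed, if $\sigma\leq1$ the left hand side is at least $\pi/\sinh(\pi/2)>1$. If
$\sigma>1$, we have $\pi/2-y_0\leq\pi/(2\sigma)$, and it is at least
$2\pi e^{-\pi/2}\sigma>\sigma$. The main term thus dominates the error when $\mu$ is
below a constant depending only on $f$. This is a contradiction.\fin

\subsection{}\label{lyap}
\textsc{Lemma : }
\emph{Let $\mu>0$ be small, and let $k\neq0$ belong to the group generated by $F$.
If $k\cdot\omega(J)=0$, then $\hat\ell_k(J)<0$.}

\st{Proof}
At order $q^2$, the Hamilton-Jacobi equation gives the Riccati equations
$$
\omega\cdot\nabla\ell+\ell^2=a,\qquad
-\omega\cdot\nabla\ell^s+(\ell^s)^2=a .
$$
Thus $w=\ell+\ell^s$ satisfies $\omega\cdot\nabla w=w(\ell^s-\ell)$. The derivative
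$\ell'=\partial_\mu\ell$ satisfies $\omega\cdot\nabla\ell'+2\ell\ell'=-f$, and so
$$
\omega\cdot\nabla(\ell'/w)=-f/w-\ell' .
$$
For our resonant $k$, this gives
\begin{equation}\label{deriv}
\partial_\mu\hat\ell_k=-\widehat{(f/w)}_k .
\end{equation}
This is a version of the classical formula for the derivative of the Lyapunov
exponent of a Schr\"odinger operator \cite{JM}.

Consider the operator $-d^2/dt^2+1-\mu f(\theta+t\omega)$ on the line. The solutions
which decay at $-\infty$ and at $+\infty$ have logarithmic derivatives $\ell(\theta)$
and $-\ell^s(\theta)$ at $t=0$. So $1/w(\theta)$ is the value of its Green function
at $(0,0)$. We expand the Green function in a Neumann series, and compute each term
by the Fourier transform in $t$:
$$
\frac1{w(\theta)}=\sum_{j\geq0}\mu^j\sum_{k_1,\dots,k_j\in\pm F}
\hat f_{k_1}\cdots\hat f_{k_j}\,e^{i(k_1+\dots+k_j)\cdot\theta}
\int_\Rm\ \prod_{l=0}^{j}
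\frac{1}{1+\big(x+(k_1+\dots+k_l)\cdot\omega\big)^2}\ \frac{dx}{2\pi}.
$$
The series converges absolutely when $\mu f(0)<1$, and all its coefficients are
positive. Hence $f/w$ has a positive Fourier coefficient at each element of the
group generated by $F$. Since $\ell=1$ when $\mu=0$, the lemma follows by integrating
(\ref{deriv}).\fin

\subsection{}
\textsc{Proof of Theorem \ref{example} : }
If $F$ spans $\Rm^n$, each $k\in\Zm^n$ has a positive multiple in the group generated
by $F$. So Lemma \ref{lyap} gives (L) at all points. In view of Lemmas \ref{whisk}
and \ref{split}, Theorem \ref{main} applies with $\mR=\Sigma$, as soon as $\mu$ is
below a constant depending only on $f$. To obtain an orbit accumulating on
$\Lambda$, we choose a sequence $V_i$ in which each element of a countable basis of
open sets that meets $\Lambda$ appears infinitely often.\fin

\subsection{}
\textsc{Remark : }
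The precise form of the coupling away from the cylinder was needed only in Lemma
\ref{split}. Add to (\ref{arnold}) a term $\epsilon\mu\,G(q,\theta)$, where $G$ is any
even real analytic function which is $O(q^3)$ and bounded by $1$ on the complex strip
of half-width $3$. In case (a) of \ref{fixed}, the new terms are $O(\mu e^t)$ at
$\xi=\chi=0$ and have Lipschitz constant $O(\mu)$, so Lemma \ref{whisk} still holds.
The function $\ell$ is unchanged, and so is Lemma \ref{lyap}. For small $\mu$, for all
such $G$ and for all $\epsilon$, the conclusion of Theorem \ref{main} therefore holds
on each connected open set of actions which is free of doubled separatrices.

\end{document}
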